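\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{introtheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\KK}{\mathrm{K}}
\newcommand{\BB}{\mathrm{B}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Cr}{\mathrm{Cr}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
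\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{On the homology of Cremona groups and scissors congruences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine the third rational homology of the plane Cremona group over an algebraically closed field of characteristic zero. It is the pre-Bloch group, which is presented by the five-term relation of the dilogarithm. Over $\CC$, the part that is odd under complex conjugation is therefore the rational scissors congruence group of hyperbolic $3$-space. We also show that the rational homology of $\Cr_2(\CC)$ has the dimension of the continuum in every degree at least three, and that for every $n$ the Borel class of degree $2n+1$ extends from $\PGL_{n+1}(\CC)$ to $\Cr_n(\CC)$.
\end{abstract}
\maketitle
\setcounter{section}{-1}

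\section{Introduction}
The Cremona group $\Cr_n(k)$ is the group of birational transformations of projective $n$-space over a field $k$. It has been studied since the nineteenth century (see \cite{Can,Des} for surveys). We are concerned with its homology as a discrete group. For $n=1$ the group is $\PGL_2(k)$, whose homology in degrees two and three is described by algebraic $K$-theory, the dilogarithm and hyperbolic volume \cite{Mat,DS,Sus90}. The problem of computing the homology for $n\geq2$ is much less advanced. Our main goal is to solve it, with rational coefficients, for the plane in degree three.

\subsection{The third homology of the plane Cremona group}
Most of what is known concerns degree one. The group $\Cr_2(\CC)$ is perfect \cite{Des}, while many higher Cremona groups have large abelian quotients \cite{BLZ,LS}. Szymik \cite{Szy} used such quotients to disprove homological stability. The Sarkisov program gives generators and relations \cite{HM,Kal,LZ}. Yang He \cite{He} extended it to all higher syzygies, obtained a spectral sequence converging to the homology, and studied it in low degrees for surfaces. To our knowledge, no homology group of $\Cr_2(\CC)$ in degree three or more had been determined, even rationally.

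Let $k$ be algebraically closed of characteristic zero. The rational \textsf{pre-Bloch group} $\cP(k)$ is the $\Q$-vector space with generators $[z]$, for $z\in k\setminus\{0,1\}$, and relations
\[
[x]-[y]+\left[\frac yx\right]-\left[\frac{1-x^{-1}}{1-y^{-1}}\right]+\left[\frac{1-x}{1-y}\right]=0\qquad(x\neq y).
\]

\begin{introtheorem}[Theorem \ref{thm:main}]\label{intro:main}
We have $\HH_1(\Cr_2(k);\Q)=\HH_2(\Cr_2(k);\Q)=0$, and there is an isomorphism, natural in $k$,
\[
\HH_3(\Cr_2(k);\Q)\cong\cP(k).
\]
It restricts to the standard inclusion $\HH_3(\PGL_2(k);\Q)\subset\cP(k)$, where $\PGL_2(k)$ acts on one factor of $\PP^1\times\PP^1$.
\end{introtheorem}

The $(-1)$-eigenspace of complex conjugation on $\cP(\CC)$ is the rational scissors congruence group of hyperbolic polyhedra \cite{DS}. The homology of $\PGL_2(\CC)$ accounts only for the classes with zero Dehn invariant. Theorem \ref{intro:main} says that the homology of $\Cr_2(\CC)$ accounts for all of them.

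The point of the theorem is degree three. The lower degrees come out of the same proof, which does not use the computations of \cite{He}. Torsion is not treated here.

\subsection{Higher degrees and higher dimensions}
We do not compute the groups beyond degree three, but we find their size.

\begin{introtheorem}[Theorem \ref{thm:all-degrees}]\label{intro:all}
For every $j\geq3$, the space $\HH_j(\Cr_2(\CC);\Q)$ has dimension $2^{\aleph_0}$.
\end{introtheorem}

In arbitrary dimension, a logarithmic integral gives a birational version of the Bott-Thurston cocycle \cite{Bot}. Combined with Goncharov's work on the Grassmannian polylogarithm \cite{Gon}, it has the following consequence.

\begin{introtheorem}[Theorem \ref{thm:borel}]\label{intro:borel}
For every $n\geq1$, the Borel class in $\HH^{2n+1}(\PGL_{n+1}(\CC);\R)$ extends to $\Cr_n(\CC)$. The space $\HH_{2n+1}(\Cr_n(\CC);\Q)$ is infinite-dimensional.
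\end{introtheorem}

\subsection{Monomial maps and the bicanonical bundle}
Theorem \ref{intro:main} rests on two ideas. For the upper bound, we take homology relative to the group of monomial transformations. This follows Suslin's use of monomial matrices in $\GL(k)$ \cite{Sus90}, and Demazure's view of $\GL_2(\Z)$ as a Weyl group of $\Cr_2(k)$ \cite{Dem}. In total degree at most three, only one term of the relative Sarkisov spectral sequence is nonzero.

For the lower bound, we observe that blowing up a point of a surface $X$ changes the cohomology of $\omega_X^{\otimes2}$ by a single line. This cohomology is therefore a birational invariant in algebraic $K$-theory modulo the classes coming from lines. The resulting characteristic class also proves Theorem \ref{intro:all}.

\subsection*{Notation}
The field $k$ is algebraically closed of characteristic zero. An algebraic group stands for its discrete group of $k$-points. Homology has rational coefficients unless others are shown. We put $A=k^\times\otimes\Q$ and $\KK_j=\KK_j(k)\otimes\Q$, and $\KK_j^{\mathrm M}\subset\KK_j$ is the span of the symbols. We write $G=\Cr_2(k)$ and use affine coordinates $(x,y)$ on the plane. The diagonal torus is $T\subset G$, and $N=T\rtimes\GL_2(\Z)$ is the group of monomial transformations. The diagonal torus of $\SL_2$ is $T_1$, its normaliser is $N_1$, and the standard representation of $\SL_2$ is $V$.

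\section{Homology relative to a torus: automorphisms of toric surfaces}
In this section we compute the low-degree homology of the automorphism group of a toric surface, relative to its monomial subgroup. We then compare the resulting classes inside $G$.

\subsection{Setting}
Let $\Gamma'\subset\Gamma$ be groups. Let $C$ be a non-negatively graded complex of $\Q[\Gamma]$-modules and let $C'$ be a $\Gamma'$-stable subcomplex. We write $\HH_*(\Gamma,\Gamma';C,C')$ for the homology of $\Gamma$ with coefficients in the cone of $\operatorname{Ind}_{\Gamma'}^{\Gamma}C'\to C$. For $C=C'=\Q$ this is the usual relative homology $\HH_*(\Gamma,\Gamma')$. Filtering by degree gives a spectral sequence
\begin{equation}\label{eq:ss}
E^1_{pq}=\HH_q(\Gamma,\Gamma';C_p,C'_p)\Longrightarrow\HH_{p+q}(\Gamma,\Gamma';C,C').
\end{equation}

Let $\mathsf K$ be the algebraic $K$-theory spectrum of $k$. A finite-dimensional representation $W$ of $\Gamma$ defines a map $\Sigma^\infty\BB\Gamma_+\to\mathsf K$, and so homomorphisms $W_*\colon\HH_j(\Gamma)\to\KK_j$. We use the following classical results.

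\begin{theorem}\label{thm:classical}
\leavevmode
\begin{enumerate}
\item \textup{(Matsumoto \cite{Mat})} The groups $\SL_2$ and $\SL_3$ are perfect, and the natural maps $\HH_2(\SL_2)\to\HH_2(\SL_3)\to\KK_2$ are isomorphisms.
\item \textup{(Suslin \cite{Sus84})} The space $\HH_3(\GL_3)$ is spanned by the images of $\HH_3(\GL_2)$ and of the third homology of the diagonal torus.
\item \textup{(Sah, Suslin \cite{Sah,Sus90})} The map $V_*$ induces an isomorphism $\HH_3(\SL_2)\cong\KK_3/\KK_3^{\mathrm M}$.
\end{enumerate}
\end{theorem}

A central isogeny is surjective on $k$-points and has finite kernel, so it does not change rational homology. Unipotent radicals are removed by the following standard lemma.

\begin{lemma}\label{lem:centre}
Let $\Gamma=U\rtimes L$, where $U$ has a finite $L$-stable central series whose quotients are $\Q$-vector spaces. Suppose that a central element $z\in L$ acts diagonalisably on these quotients, with eigenvalues in $\Q_{>1}$. Then $\HH_*(\Gamma)\cong\HH_*(L)$.
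\end{lemma}
\begin{proof}
For $q>0$, the space $\HH_q(U)$ has a finite filtration whose pieces are subquotients of tensor products of exterior powers of those quotients, of total degree $q$. Hence $z-1$ is invertible on $\HH_q(U)$. Since $z$ is central, $z-1$ induces zero on $\HH_*(L;\HH_q(U))$. These groups therefore vanish.
\end{proof}

\subsection{The pre-Bloch group and the monomial group}
The next lemma is a relative form of the Bloch-Wigner sequence \cite{DS}.

\begin{lemma}\label{lem:bloch}
We have $\HH_q(\SL_2,N_1)=0$ for $q\leq2$, and $\HH_3(\SL_2,T_1)\cong\HH_3(\SL_2,N_1)\cong\cP(k)$. The boundary map to $\HH_2(T_1)=\Lambda^2A$ gives an exact sequence
\[
0\to\HH_3(\SL_2)\to\cP(k)\xrightarrow{\ \partial\ }\Lambda^2A\to\KK_2\to0.
\]
\end{lemma}
\begin{proof}
Let $C$ be the oriented chain complex of the full simplex on the set $\PP^1(k)$, and let $C'$ be that of the edge $\{0,\infty\}$. Both resolve $\Q$, so \eqref{eq:ss} converges to $\HH_*(\SL_2,N_1)$. The column $p=0$ is the homology of a Borel subgroup relative to $T_1$, which vanishes by Lemma \ref{lem:centre}. The column $p=1$ vanishes because $C_1$ is induced from $C'_1$.

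For $p\geq2$ the stabilisers are finite, so only the coinvariants of $C_p$ remain. Those of $C_2$ vanish, since every triple of points admits an odd symmetry. Thus the relative homology is zero below degree three. In degree three it is the cokernel of $(C_4)_{\SL_2}\to(C_3)_{\SL_2}$. The cross-ratio identifies this with $\cP(k)$, because the relations $[z]=-[1/z]=-[1-z]$ hold there \cite{DS}.

Finally, the Weyl group acts on $\HH_q(T_1)=\Lambda^qA$ by $(-1)^q$. So $\HH_2(T_1)\cong\HH_2(N_1)$ and $\HH_3(N_1)=0$. The long exact sequences of the two pairs give the remaining assertions.
\end{proof}

\begin{lemma}\label{lem:monomial}
The coinvariants of $\GL_2(\Z)$ on $\HH_2(T)$ are zero, and $\HH_j(N)=0$ for $j=1,2,3$. In particular, $\HH_j(G)\to\HH_j(G,N)$ is an isomorphism for $j=1,2,3$.
\end{lemma}
\begin{proof}
Let $Y=\Q^2$ be the rational cocharacter space of $T$, so that $\HH_q(T)=\Lambda^q(A\otimes Y)$. For odd $q$ the central element $-1$ acts by $-1$, so $\HH_*(\GL_2(\Z);\HH_q(T))=0$. For $q=2$ we have
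\begin{equation}\label{eq:H2T}
\HH_2(T)=(\Lambda^2A\otimes\Sym^2Y)\oplus(\Sym^2A\otimes\det Y).
\end{equation}
The group $\GL_2(\Z)$ is the amalgam of dihedral groups $D_8$ and $D_{12}$, of orders $8$ and $12$, along the group $D_4$ generated by $-1$ and the exchange of coordinates. For any rational module $M$, its homology thus vanishes above degree one, and there is an exact sequence
\[
0\to\HH_1(\GL_2(\Z);M)\to M_{D_4}\to M_{D_8}\oplus M_{D_{12}}\to\HH_0(\GL_2(\Z);M)\to0.
\]
For $M=\Q$ this gives $\HH_1=0$. For $M=\det Y$ all terms vanish, since $D_4$ contains a reflection. For $M=\Sym^2Y$ we have $\HH_0=0$, because no nonzero quadratic form is $\GL_2(\Z)$-invariant. The three spaces of coinvariants have dimensions $2$, $1$ and $1$, so $\HH_1=0$ as well. The lemma follows from the Hochschild-Serre spectral sequence.
\end{proof}

\subsection{Toric surfaces}
Let $S$ be a smooth projective toric compactification of $T$. Then $\Aut(S)$ is a linear algebraic group with maximal torus $T$. An automorphism normalising $T$ preserves the open orbit and is monomial. Hence the normaliser of $T$ is $\Aut(S)\cap N$. A \textsf{root homomorphism} is a homomorphism $\SL_2\to\Aut(S)$ attached to a root of the Levi subgroup containing $T$.

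\begin{proposition}\label{prop:toric}
Let $\Aut^\circ(S)\subset\Gamma\subset\Aut(S)$, and let $\epsilon\colon\Gamma/\Aut^\circ(S)\to\{\pm1\}$ be a character. Then $\HH_q(\Gamma,\Gamma\cap N;\epsilon)=0$ for $q\leq2$. If $\Gamma$ is connected, then $\HH_3(\Gamma,\Gamma\cap N)$ is spanned by the images of $\cP(k)=\HH_3(\SL_2,T_1)$ under the root homomorphisms.
\end{proposition}
\begin{proof}
Maximal tori are conjugate, so $\Gamma\cap N$ meets every component of $\Gamma$. The relative homology is therefore obtained from that of the identity component by twisting with $\epsilon$ and taking coinvariants under a finite group. We may thus assume that $\Gamma$ is connected.

By \cite{Dem} and \cite[\S4]{Cox}, we have $\Gamma=U\rtimes L$ with the following description. The group $L\supset T$ is a quotient of a product of general linear groups acting linearly on the Cox coordinates. The root subgroups of $U$ add to one coordinate a multiple of a monomial of total degree at least two. The cocharacter that scales all coordinates is central in $L$, and its weights on the Lie algebra of $U$ are nonzero and of the same sign. Hence $\Gamma\cap N\subset L$, and Lemma \ref{lem:centre} lets us replace $\Gamma$ by $L$. Up to central isogeny, $L$ is one of
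\[
\mathbf G_m^2,\qquad\SL_2\times\mathbf G_m,\qquad\SL_2\times\SL_2,\qquad\SL_3.
\]
Suppose that two pairs $(L_i,M_i)$ have no relative homology below degree three. By the K\"unneth formula, the same holds for $(L_1\times L_2,M_1\times M_2)$, and
\begin{equation}\label{eq:kunneth}
\HH_3(L_1\times L_2,M_1\times M_2)\cong\HH_3(L_1,M_1)\oplus\HH_3(L_2,M_2)
\end{equation}
through the inclusions and projections. With Lemma \ref{lem:bloch}, this settles the first three cases.

Let $M$ be the normaliser of the diagonal torus in $\SL_3$. Its homology is the space of $S_3$-coinvariants of the homology of the torus. So $\HH_1(M)=0$, and \eqref{eq:H2T} gives $\HH_2(M)\cong\Lambda^2A$. The map $\HH_2(N_1)\to\HH_2(M)$ is an isomorphism, since a coroot has nonzero length. By Theorem \ref{thm:classical}(1) and Lemma \ref{lem:bloch}, we get $\HH_q(\SL_3,M)=0$ for $q\leq2$. We also see that $\cP(k)$ maps onto the kernel of $\HH_2(M)\to\HH_2(\SL_3)$.

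It remains to check that $\HH_3(\SL_3)$ is spanned by $\HH_3(\SL_2)$ and classes from the torus. We have
\[
\HH_3(\GL_2)=\HH_3(\SL_2)\oplus(\HH_2(\SL_2)\otimes A)\oplus\Lambda^3A,
\]
and the last two summands come from the torus. Now apply Theorem \ref{thm:classical}(2) and the surjection $\HH_3(\GL_3)\to\HH_3(\PGL_3)=\HH_3(\SL_3)$.
\end{proof}

\subsection{Comparison of the Hirzebruch surfaces}
For $n\in\Z$, define $\rho_n\colon\SL_2\to G$ by
\[
\rho_n\begin{pmatrix}a&b\\c&d\end{pmatrix}(x,y)=\left(\frac{ax+b}{cx+d},\frac{y}{(cx+d)^n}\right).
\]
Up to conjugation by $N$, this is the only root homomorphism of the Hirzebruch surface $\FF_{|n|}$, and $\rho_1$ is the only one of $\PP^2$. Let
\[
\phi_n\colon\cP(k)=\HH_3(\SL_2,T_1)\longrightarrow\HH_3(G,N)\cong\HH_3(G)
\]
be the induced map. Recall that conjugation by an element of $N$ acts trivially on $\HH_*(G,N)$.

\begin{proposition}\label{prop:hirzebruch}
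For every $n\in\Z$ we have $\phi_n=(1+n^2/4)\,\phi_0$.
\end{proposition}
\begin{proof}
We first show that $\phi_n$ is polynomial in $n$. Let $J=k(x)^\times\rtimes\SL_2$, with $(f,g)$ acting on the plane by $(x,y)\mapsto(gx,f(x)y)$. The subgroup $J'=k^\times\times T_1$ maps into $T$. The homomorphism $\rho_n$ lifts to $\tilde\rho_n(g)=((cx+d)^{-n},g)$. We have $\tilde\rho_n=\psi_n\tilde\rho_1$, where $\psi_n(f,g)=(f^n,g)$ is an endomorphism of the pair $(J,J')$.

The relative Hochschild-Serre spectral sequence filters $\HH_3(J,J')$ by subquotients of
\[
\HH_{3-q}\bigl(\SL_2,T_1;\Lambda^q(k(x)^\times\otimes\Q),\Lambda^qA\bigr),\qquad0\leq q\leq3.
\]
On the $q$th piece $\psi_n$ acts by $n^q$. So $\psi_2$ is diagonalisable, and its eigenspaces split the filtration. Every $\psi_n$ commutes with $\psi_2$ and hence acts on the $q$th eigenspace by $n^q$. Therefore $\phi_n$ is a polynomial in $n$ of degree at most three. The monomial map $(x,y)\mapsto(x,1/y)$ conjugates $\rho_n$ to $\rho_{-n}$, so
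\[
\phi_n=\phi_0+n^2\phi'
\]
for a map $\phi'$ independent of $n$. It suffices to prove that $\phi_{-2}=2\phi_0$.

Consider the diagonal action $\Delta(g)(x,y)=(gx,gy)$. By \eqref{eq:kunneth}, the induced map $\Delta_*\colon\cP(k)\to\HH_3(G,N)$ is the sum of the maps given by the actions on the two coordinates. These actions are conjugate under $N$, so $\Delta_*=2\phi_0$. Set
\[
h(x,y)=\left(x,\frac{xy}{y-x}\right),\qquad m(x,y)=\left(x,\frac y{x^2}\right).
\]
The map $h$ is an involution and commutes with $\Delta(T_1)$. Conjugation by $h$ is the identity on $\HH_3(G)$ and on $\HH_2(\Delta(T_1))$. It is thus unipotent on $\HH_3(G,\Delta(T_1))$. Being an involution, it is the identity. Since $m\in N$, the conjugate $\Delta'=(mh)\Delta(mh)^{-1}$ satisfies $\Delta'_*=\Delta_*$.

The second coordinate of $mh(x,y)$ is $1/(y-x)+1/x$, and
\[
\frac1{gy-gx}=\frac{(cx+d)^2}{y-x}+c(cx+d).
\]
It follows that
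\[
\Delta'(g)(x,y)=\bigl(gx,(cx+d)^2y+\beta_g(x)\bigr)
\]
with $\beta_g\in k(x)$, and that $\beta_g=0$ for $g\in T_1$. So $\Delta'$ and $\rho_{-2}$ lift to maps of pairs $(\SL_2,T_1)\to(k(x)\rtimes J,J')$ with the same projection to $(J,J')$. This projection is a homology isomorphism, by Lemma \ref{lem:centre} applied to the central element $2\in k(x)^\times$. Hence $\phi_{-2}=\Delta'_*=2\phi_0$.
\end{proof}

\section{The Sarkisov complex}
The goal of this section is to show that $\phi_0$ is surjective.

\subsection{Setting}
A \textsf{model} is a smooth projective surface with a birational map to $\PP^2$, taken up to isomorphism compatible with that map. It is \textsf{$T$-toric} if the birational action of $T$ on it is regular.

\begin{definition}
A \textsf{cell} $w=(S\to B)$ is either a del Pezzo model $S$ with $B$ a point, or a model $S$ with a conic bundle structure over $B\cong\PP^1$. Its \textsf{dimension} is $|w|=\operatorname{rank}\Pic(S)-\dim B-1$. We write $w'\leq w$ if the birational map $S\dashrightarrow S'$ is a morphism and $S\to B$ factors as $S\to S'\to B'\to B$.
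\end{definition}

Here a singular fibre of a conic bundle is a union of two $(-1)$-curves, so the dimension of a conic bundle is its number of singular fibres. Cells are the rank $r$ fibrations of \cite{LZ}. They form a poset $\cW$ on which $G$ acts. The stabiliser $G_w$ consists of the automorphisms of $S$ that permute the fibres, and it contains $\Aut^\circ(S)$. Let $\epsilon_w$ be the determinant of its action on $\Pic(S)$.

The contractibility statement below is due to Y.~He \cite{He}, whose construction works in every dimension. We give a short proof for surfaces, based on the geography of models as used in \cite{HM,Kal}.

\begin{proposition}\label{prop:contractible}
The order complex of $\cW$ is contractible. For each cell $w$, the order complex of $\cW_{<w}$ is a sphere of dimension $|w|-1$, and $G_w$ acts on its reduced homology by $\epsilon_w$.
\end{proposition}
\begin{proof}
Fix a model $X$. Let $\Omega_X\subset\Pic(X)_\R$ be the set of classes $D=K_X+L$, with $L$ ample, which are pseudo-effective but not big. Since $K_X$ is not pseudo-effective, each ray of ample classes contains exactly one such $L$. So $\Omega_X$ is homeomorphic to the projectivised ample cone, and it is contractible.

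For $D\in\Omega_X$, the $D$-minimal model program contracts a sequence of $(-1)$-curves. It gives a morphism $\pi\colon X\to S$ and the Zariski decomposition $D=\pi^*P+E$, where the support of $E$ is the exceptional locus of $\pi$. The class $P=K_S+\pi_*L$ is nef and not big, and $\pi_*L$ is ample. By the basepoint-free theorem, either $P=0$ and $S$ is del Pezzo, or $P$ is a positive multiple of the fibre class of a conic bundle. This defines a cell $w(D)$.

Every curve contracted by $\pi$ lies in the total transform of a $(-1)$-curve on which the image of $D$ is negative. It therefore has $L$-degree less than $1$. The fibre class has $L$-degree $2$. There are finitely many effective integral classes of bounded degree, so $w(D)$ takes finitely many values on each compact subset of $\Omega_X$.

Now let $w=(S\to B)$ be any cell for which $\pi\colon X\to S$ is a morphism. Let $\sigma_w$ be the closed simplicial cone spanned by the irreducible $\pi$-exceptional curves and, if $B$ is a curve, the pulled-back fibre class $F$. Its elements are pseudo-effective and not big. Their expression in these generators is their Zariski decomposition. Hence, for $D\in\Omega_X$,
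\begin{equation}\label{eq:cones}
D\in\sigma_w\iff w\leq w(D).
\end{equation}
The set $\sigma_w\cap\Omega_X$ is convex. It contains a class $D_w$ with $w(D_w)=w$. To find one, take $L=-\pi^*K_S+bF-E'$, where $b$ is large and $E'$ is a small exceptional divisor with $-E'$ ample over $S$. The term $bF$ is omitted if $B$ is a point.

Give $\cW$ the topology whose closed sets are the upward closed subsets. By \eqref{eq:cones} and local finiteness, the map $w(\,\cdot\,)\colon\Omega_X\to\cW$ is continuous. The map $\mu\colon|\cW|\to\cW$ sending an open simplex to its least vertex is a weak equivalence \cite{McC}.

Let $\mathcal F\subset\cW$ be finite, and choose $X$ dominating all its surfaces. By \eqref{eq:cones} and convexity, the assignment $w\mapsto D_w$ extends linearly to $f\colon|\mathcal F|\to\Omega_X$, with $w(f(t))\geq\mu(t)$ for all $t$. Pointwise comparable continuous maps to $\cW$ are homotopic. So the restriction of $\mu$ to $|\mathcal F|$ factors through $\Omega_X$ up to homotopy. Thus $|\mathcal F|\to|\cW|$ is null-homotopic, and $|\cW|$ is contractible.

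We turn to $\cW_{<w}$. Suppose that $w$ is a conic bundle with singular fibres $E_i+E_i'$, for $1\leq i\leq p$. A cell below $w$ is obtained by contracting at most one component of each fibre. So $\cW_{<w}$ is the poset of proper faces of a $p$-cube. The classes $K_S$, $F$ and $E_i-E_i'$ form a basis of $\Pic(S)_\Q$, so the orientation character is $\epsilon_w$.

Suppose that $w$ is a del Pezzo surface $S$, and take $X=S$. Every class on the boundary of the pseudo-effective cone has a small positive multiple in $\Omega_S$. It therefore lies in the relative interior of exactly one cone $\sigma_{w'}$ with $w'\leq w$, and $\sigma_w=\{0\}$. So the cones with $w'<w$ triangulate the projectivised boundary, with face poset opposite to $\cW_{<w}$. This boundary is a sphere of dimension $|w|-1$, on which $G_w$ acts with degree $\epsilon_w$.
\end{proof}

It follows that $\cW$ is the face poset of a contractible regular CW complex. Its cellular chain complex is a resolution of $\Q$, with terms
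\[
C_p=\bigoplus_{w}\operatorname{Ind}_{G_w}^G\epsilon_w,
\]
where $w$ runs over representatives of the orbits of $p$-cells.

\subsection{The upper bound}
\begin{lemma}\label{lem:cells}
Let $w$ be a cell which is not in the $G$-orbit of a $T$-toric cell. Then $|w|\geq3$. If $|w|=3$, then $\epsilon_w$ is non-trivial.
\end{lemma}
\begin{proof}
Del Pezzo surfaces of degree at least six and Hirzebruch surfaces are toric. It remains to consider a conic bundle $S$ with $p$ singular fibres, where $1\leq p\leq3$.

It has a section of negative self-intersection. Indeed, contract $S$ to some $\FF_m$. Take the strict transform of the negative section if $m>0$, or of the horizontal section through a blown-up point if $m=0$. Say its self-intersection is $-n$. Contracting the fibre components that miss it presents $S$ as the blow-up of $\FF_n$ at $p$ points. They lie in distinct fibres of the complement of the negative section, which is the total space of $\mathcal O(n)$.

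Suppose that a section of $\mathcal O(n)$ passes through the points, as is always the case when $p\leq n+1$. After a translation they lie on the zero section. If $p\leq2$, an element of $\SL_2$ moves them over $\{0,\infty\}$, so $S$ is toric. If $p=3$, an element of $\SL_2$ exchanges two of them and fixes the third.

Otherwise $p=3$ and $n=1$. The three points and the image of the negative section are then four points in general position in $\PP^2$. A projective transformation exchanges two of the three points and fixes the other two.

In both cases with $p=3$, we have found an element of $G_w$ that exchanges two exceptional classes and fixes the third and $\Pic(\FF_n)$. Its determinant is $-1$.
\end{proof}

\begin{proposition}\label{prop:upper}
We have $\HH_1(G)=\HH_2(G)=0$, and $\phi_0\colon\cP(k)\to\HH_3(G)$ is surjective.
\end{proposition}
\begin{proof}
A cell below a $T$-toric cell is $T$-toric, so these cells span an $N$-stable subcomplex $C'\subset C$. Suppose that $g\in G$ carries a $T$-toric cell $w$ to a $T$-toric cell $w'$. Then $T$ and $gTg^{-1}$ are maximal tori of $G_{w'}$. After multiplying $g$ by an element of $G_{w'}$ they are equal, and then $g\in N$. So each $G$-orbit contains at most one $N$-orbit of $T$-toric cells.

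By Shapiro's lemma, the term $E^1_{pq}$ of \eqref{eq:ss} for $(G,N;C,C')$ is a sum over the orbits of $p$-cells. The orbit of a $T$-toric cell $w$ contributes $\HH_q(G_w,G_w\cap N;\epsilon_w)$. Any other orbit contributes $\HH_q(G_w;\epsilon_w)$. By Proposition \ref{prop:toric} and Lemma \ref{lem:cells}, all terms with $p+q\leq3$ vanish except $E^1_{0,3}$.

The augmentation gives a factorisation
\[
\HH_j(G)=\HH_j(G;C)\longrightarrow\HH_j(G,N;C,C')\longrightarrow\HH_j(G,N),
\]
and the composite is an isomorphism for $j=1,2,3$ by Lemma \ref{lem:monomial}. Hence $\HH_1(G)=\HH_2(G)=0$, and $E^1_{0,3}$ maps onto $\HH_3(G,N)$. The $0$-cells are $\PP^2$ and the rulings of the surfaces $\FF_n$, and their stabilisers are connected. By Proposition \ref{prop:toric}, the images of the maps $\phi_n$ span $\HH_3(G,N)$. By Proposition \ref{prop:hirzebruch}, these images all equal that of $\phi_0$.
\end{proof}

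\begin{remark}
One can see directly that $\HH_2(\PGL_3)=\KK_2$ maps to zero in $\HH_2(G)$. It is a quotient of $\HH_2(T)$, and $\HH_2(T)$ already maps to zero in $\HH_2(N)$.
\end{remark}

\section{The bicanonical characteristic class}
We now construct the invariant which shows that $\phi_0$ is injective.

\subsection{Setting}
Let $\mathsf L=\Sigma^\infty\BB k^\times_+$. The tautological character of $k^\times$ gives a map of ring spectra $\ell\colon\mathsf L\to\mathsf K$. Let $\mathsf C$ be its cofibre. We have $\pi_j(\mathsf L)_\Q=\Lambda^jA$, and $\ell$ sends $u_1\wedge\dots\wedge u_j$ to the symbol $\{u_1,\dots,u_j\}$. So there are exact sequences
\begin{equation}\label{eq:cofibre}
0\to\KK_j/\KK_j^{\mathrm M}\to\pi_j(\mathsf C)_\Q\to\Lambda^{j-1}A.
\end{equation}

Let $\cX$ be the simplicial set whose $m$-simplices are the chains of models $X_0\leftarrow\dots\leftarrow X_m$ in which $X_m\to X_0$ is the blow-up of a finite set of distinct points of $X_0$. It is the standard triangulation of the \textsf{blow-up complex} of Lonjou and Urech. They proved that this cube complex is $\mathrm{CAT}(0)$ \cite[Theorem 1.1]{LU}, so $\cX$ is contractible. Let $\cY\supset\cY^0$ be the Borel constructions for the action of $G$ on $\cX$ and on its vertex set. Then
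\[
\cY\simeq\BB G,\qquad\cY^0\simeq\coprod_X\BB\Aut(X),
\]
where $X$ runs over the isomorphism classes of smooth projective rational surfaces.

Let $\pi\colon X'\to X$ be the blow-up of a finite set of points, with exceptional divisor $E$. We have $\omega_{X'}^{\otimes2}=\pi^*\omega_X^{\otimes2}\otimes\mathcal O(2E)$ and $\mathrm R\pi_*\mathcal O(E)=\mathcal O_X$. The bundle $\mathcal O(2E)$ has degree $-2$ on each component of $E$. Hence
\begin{equation}\label{eq:line}
\pi_*\omega_{X'}^{\otimes2}=\omega_X^{\otimes2},\qquad\mathrm R^1\pi_*\omega_{X'}^{\otimes2}=\bigoplus_p\lambda_p,
\end{equation}
where $p$ runs over the blown-up points and $\lambda_p$ is a one-dimensional space supported at $p$. If $e$ is the edge of $\cX$ given by blowing up a single point $p$, we write $\chi_e\colon G_e\to k^\times$ for the character by which its stabiliser acts on $\lambda_p$.

\subsection{Construction}
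\begin{proposition}\label{prop:class}
There is a map of cofibre sequences of spectra
\[
\begin{array}{ccccc}
\Sigma^\infty\cY^0_+&\longrightarrow&\Sigma^\infty\cY_+&\longrightarrow&\Sigma^\infty(\cY/\cY^0)\\
\downarrow&&\downarrow&&\downarrow\\
\mathsf K&\longrightarrow&\mathsf C&\longrightarrow&\Sigma\mathsf L
\end{array}
\]
with the following properties.
\begin{enumerate}
\item On $\HH_j(\Aut(X))$, the left map induces $\sum_i(-1)^i\,\HH^i(X,\omega_X^{\otimes2})_*$.
\item Let $e$ be the blow-up of one point, oriented towards the blown-up surface, and let $z\in\HH_{j-1}(G_e)$. The right map sends $e\times z\in\HH_j(\cY,\cY^0)$ to $\pm\chi_{e*}z\in\Lambda^{j-1}A$, with a sign that depends only on $j$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use Waldhausen's relative construction. Let $\mathcal B$ be the category of cochain complexes of $k$-vector spaces with finite-dimensional total cohomology, and with cardinality below a fixed large bound. Cofibrations are the injections, and weak equivalences are the quasi-isomorphisms. Its $K$-theory spectrum is $\mathsf K$ \cite{TT}.

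Let $\mathcal A$ be the following category. An object is a complex in $\mathcal B$ with cohomology only in degree one, together with a decomposition of $\HH^1$ as a direct sum of an unordered set of lines. A morphism is a chain map that sends each of these lines to zero or onto one of the lines of the target. Cofibrations are the morphisms that are injective both on complexes and on $\HH^1$. Weak equivalences are the quasi-isomorphisms.

The pushout of a cofibration $R'\to R$ along $R'\to R''$ is the pushout of complexes. Its lines are those of $R''$ and those of $R$ that do not come from $R'$. Thus $\mathcal A$ is a Waldhausen category, and the forgetful functor $f\colon\mathcal A\to\mathcal B$ is exact.

Let $\mathcal A_0\subset\mathcal A$ consist of the complexes concentrated in degree one. There are natural weak equivalences $\HH^1(R)[-1]\leftarrow\tau_{\leq1}R\to R$ of exact endofunctors of $\mathcal A$. So the inclusion of $\mathcal A_0$ is an equivalence on $K$-theory, with inverse $\HH^1$. Taking the union of the lines identifies $\mathcal A_0$ with the category of pointed free $k^\times$-sets with finitely many orbits. By the Barratt-Priddy-Quillen-Segal theorem (\cite{Seg}, \cite[\S1.8]{Wal}), the objects with one line give an equivalence $\mathsf L\simeq K(\mathcal A)$. Under it $K(f)=-\ell$, because of the shift in degree.

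An object of Waldhausen's category $S_mf$ is a sequence of cofibrations $R_0\to\dots\to R_m$ in $\mathcal B$, together with a lift to $S_m\mathcal A$ of the diagram of quotients $R_j/R_i$. By \cite[\S1.5]{Wal}, the sequence of simplicial Waldhausen categories
\begin{equation}\label{eq:wald}
\mathcal B\longrightarrow S_\bullet f\longrightarrow S_\bullet\mathcal A
\end{equation}
induces on $K$-theory the cofibre sequence $\mathsf K\to\mathsf C\to\Sigma\mathsf L$, up to sign.

For a model $X$, let $R(X)\in\mathcal B$ be the complex of global sections of the cosimplicial Godement resolution of $\omega_X^{\otimes2}$. Pullback of forms makes it a strict contravariant functor for birational morphisms $\pi\colon X'\to X$. The map $R(X)\to R(X')$ is injective. Indeed, $\pi$ is closed, so $(\pi_*\mathcal F')_x$ embeds in $\prod_{y\in\pi^{-1}(x)}\mathcal F'_y$ for every sheaf $\mathcal F'$. Hence injectivity of a map $\mathcal F\to\pi_*\mathcal F'$ is preserved at each step of the Godement construction.

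To a simplex $X_0\leftarrow\dots\leftarrow X_m$ of $\cX$ we attach the sequence $R(X_0)\to\dots\to R(X_m)$. By \eqref{eq:line}, the cohomology of $R(X_j)/R(X_i)$ lies in degree one. It is the sum of the lines $\lambda_p$ over the points blown up in $X_j\to X_i$. These points lie over distinct points of $X_0$. The maps between the quotients come from maps of complexes of sheaves on $X_0$, so they respect the lines. We have thus obtained an object of $S_mf$.

This assignment commutes with the simplicial operators and is functorial for isomorphisms of chains of surfaces. So it is a simplicial functor from the action groupoid of $G$ on $\cX$ to the category of weak equivalences of $S_\bullet f$. It sends constant chains into $\mathcal B$, and therefore to the zero object of $S_\bullet\mathcal A$. Take realisations and apply the natural map $\Sigma^\infty|w\mathcal C|\to K(\mathcal C)$ to the three terms of \eqref{eq:wald}. This gives the diagram.

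Property (1) follows from the additivity theorem, applied to the filtration of $R(X)$ by truncations. For (2), the map on $e\times\BB G_e$ lands in the $1$-skeleton $\Sigma|w\mathcal A|$ of $|wS_\bullet\mathcal A|$. After applying $\HH^1$, it is the suspension of the map that classifies the line $\lambda_p$.
\end{proof}

We write $\kappa_j\colon\HH_j(G)\to\pi_j(\mathsf C)_\Q$ for the map induced by the middle arrow. We write $\delta\colon\HH_3(G)\to\Lambda^2A$ for the composite of $\kappa_3$ with the last map of \eqref{eq:cofibre}.

\subsection{The lower bound}
To evaluate $\kappa_j$ on a del Pezzo surface $X$, note that $\omega_X^{\otimes2}$ has cohomology only in degree two. By Serre duality it equals $\HH^0(X,\omega_X^{-1})^\vee$. For the action $\rho_0$ on $\FF_0=\PP^1\times\PP^1$ this gives
\begin{equation}\label{eq:F0}
\HH^2(\FF_0,\omega^{\otimes2})\cong(\Sym^2V)^{\oplus3}.
\end{equation}

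\begin{lemma}\label{lem:index}
On $\HH_3(\SL_2)$ we have $(\Sym^iV)_*=\binom{i+2}3V_*$.
\end{lemma}
\begin{proof}
The map $W_*$ is additive in $W$. Since $\HH_1(\SL_2)=0$, every class of degree three is primitive. Hence $(W\otimes W')_*=\dim(W')\,W_*+\dim(W)\,W'_*$ on $\HH_3(\SL_2)$. Now use induction and $V\otimes\Sym^iV\cong\Sym^{i+1}V\oplus\Sym^{i-1}V$.
\end{proof}

The map $\delta$ vanishes on the third homology of the automorphism group of every model. Nevertheless it recovers the Dehn invariant $\partial$ of Lemma \ref{lem:bloch}.

\begin{proposition}\label{prop:dehn}
We have $\delta\circ\phi_0=\pm24\,\partial$.
\end{proposition}
\begin{proof}
For a $T$-toric model $X$, put
\[
\Theta_X=\sum_i(-1)^i\sum_\chi\chi_*\colon\HH_2(T)\to\Lambda^2A,
\]
where $\chi$ runs over the weights of $T$ on $\HH^i(X,\omega_X^{\otimes2})$, with multiplicity. Let $e$ be the edge given by the blow-up $X'\to X$ of a fixed point, and let $g\in\GL_2(\Z)$. By \eqref{eq:line} and transport of structure,
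\begin{equation}\label{eq:theta}
\Theta_X-\Theta_{X'}=\chi_{e*},\qquad\Theta_{g^{-1}X}(z)=\Theta_X(gz).
\end{equation}

Take $X=\FF_0$. Let $\xi\in\cP(k)$ and set $z=\rho_{0*}\partial\xi\in\HH_2(T)$. By Lemma \ref{lem:monomial} we can write
\[
z=\sum_i(g_iz_i-z_i),\qquad g_i\in\GL_2(\Z),\quad z_i\in\HH_2(T).
\]
Join $X$ to $g_i^{-1}X$ by a path $\gamma_i$ of toric blow-ups and blow-downs. Let $\cY_T\supset\cY_T^0$ be the Borel constructions for the action of $N$ on the $T$-toric part of $\cX$ and on its vertex set. Since $T$ fixes each path, we have a class
\[
c=\sum_i\gamma_i\times z_i\in\HH_3(\cY_T,\cY_T^0).
\]
In $\HH_2(\cY_T^0)$, the class $z_i$ at the vertex $g_i^{-1}X$ equals the class $g_iz_i$ at the vertex $X$. So the boundary of $c$ is $z$, placed at $X$.

Choose a chain $c_0$ in $\BB\Aut(X)$ that represents $\rho_{0*}\xi\in\HH_3(\Aut(X),T)$. Choose a chain $c_1$ in $\cY_T$ that represents $c$ and has the same boundary as $c_0$. Then $c_0-c_1$ gives a cycle in $\cY\simeq\BB G$. The chain $c_1$ comes from $\BB N$, so this cycle represents $\phi_0(\xi)$.

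The chain $c_0$ lies in $\cY^0$, so the image of the cycle in $\HH_3(\cY,\cY^0)$ is that of $-c$. Apply Proposition \ref{prop:class}(2) to each edge of each $\gamma_i$. By \eqref{eq:theta} the sums telescope, and we get
\[
\delta\phi_0(\xi)=\pm\sum_i\bigl(\Theta_{g_i^{-1}X}(z_i)-\Theta_X(z_i)\bigr)=\pm\Theta_X(z).
\]
By \eqref{eq:F0}, the weights of $T_1$ are $2$, $0$ and $-2$, each with multiplicity three. The character $t\mapsto t^a$ acts on $\Lambda^2A$ by $a^2$. Hence $\Theta_X(z)=24\,\partial\xi$.
\end{proof}

\begin{theorem}\label{thm:main}
We have $\HH_1(G)=\HH_2(G)=0$, and $\phi_0\colon\cP(k)\to\HH_3(G)$ is an isomorphism. Its restriction to $\HH_3(\SL_2)$ is $\rho_{0*}$.
\end{theorem}
\begin{proof}
The last assertion holds by the definition of $\phi_0$. By Proposition \ref{prop:upper}, only injectivity remains. Suppose that $\phi_0(\xi)=0$. Proposition \ref{prop:dehn} gives $\partial\xi=0$, so $\xi\in\HH_3(\SL_2)$ by Lemma \ref{lem:bloch}. By Proposition \ref{prop:class}(1), formula \eqref{eq:F0} and Lemma \ref{lem:index},
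\[
0=\kappa_3(\rho_{0*}\xi)=12\,V_*\xi\quad\text{in }\KK_3/\KK_3^{\mathrm M}\subset\pi_3(\mathsf C)_\Q.
\]
Theorem \ref{thm:classical}(3) now gives $\xi=0$.
\end{proof}

\subsection{Higher degrees}
\begin{theorem}\label{thm:all-degrees}
For every $j\geq3$, the space $\HH_j(\Cr_2(\CC))$ has dimension $2^{\aleph_0}$.
\end{theorem}
\begin{proof}
The upper bound is the cardinality of the group. Let $\mathcal U$ be a transcendence basis of $\CC$ over $\overline\Q$; it has cardinality $2^{\aleph_0}$. The elements $u\wedge(1-u)$, for $u\in\mathcal U$, are linearly independent in $\Lambda^2A$ and lie in the image of $\partial$. With Theorem \ref{thm:main}, this proves the case $j=3$.

Let $j=3+b$ with $b\geq1$. Let $\SL_2\times\CC^\times$ act on $\PP^2$ through $W=V\oplus t$, where $t$ is the tautological character of $\CC^\times$. Then
\begin{equation}\label{eq:P2}
\HH^2(\PP^2,\omega^{\otimes2})\cong\Sym^3W\otimes(\det W)^{-1}\cong\bigoplus_{i=0}^3\Sym^iV\otimes t^{2-i}.
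\end{equation}
The product in $K$-theory is induced by the tensor product. So, for $\xi\in\HH_3(\SL_2)$, Proposition \ref{prop:class}(1) and Lemma \ref{lem:index} show that $\kappa_j$ sends the image of $\xi\times(u_1\wedge\dots\wedge u_b)$ to
\[
\sum_{i=0}^3\binom{i+2}3(2-i)^b\;V_*\xi\cdot\{u_1,\dots,u_b\}=\bigl(1+10(-1)^b\bigr)\,V_*\xi\cdot\{u_1,\dots,u_b\}
\]
in $\KK_j/\KK_j^{\mathrm M}$. The coefficient is never zero.

By Borel's theorem \cite{Bor} and Theorem \ref{thm:classical}(3), we can take $\xi$ defined over $\overline\Q$ with $\beta=V_*\xi$ nonzero in $\KK_3(\overline\Q)\otimes\Q$. Consider the products $\beta\cdot\{u_1,\dots,u_b\}$, one for each $b$-element subset of $\mathcal U$. Field extensions are injective on rational $K$-theory. The iterated residue at $u_1=\dots=u_b=0$ sends the product indexed by this subset to $\pm\beta$, and all the others to zero. So the products are linearly independent in the rational $K$-theory of $\overline\Q(\mathcal U)$, and hence in $\KK_j$.

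Finally, $\beta$ has Adams weight $2$, so the products have weight $j-1$. The space $\KK_j^{\mathrm M}$ has weight $j$. The products therefore remain independent modulo $\KK_j^{\mathrm M}$.
\end{proof}

\begin{remark}
For $b=0$, formula \eqref{eq:P2} gives $\kappa_3\rho_{1*}=(1+4+10)V_*=15\,V_*$. We found above that $\kappa_3\rho_{0*}=12\,V_*$. The ratio $5/4$ agrees with Proposition \ref{prop:hirzebruch}, whose proof made no use of $\kappa_3$.
\end{remark}

\section{Borel classes in higher dimensions}
We finish with a class that exists in every dimension. Let $n\geq1$. For nonzero rational functions $f_0,\dots,f_{2n}$ on $\mathbf{CP}^n$, put
\[
\mathcal I(f_0,\dots,f_{2n})=\int_{\mathbf{CP}^n}\log|f_0|\;\dd\log|f_1|\wedge\dots\wedge\dd\log|f_{2n}|.
\]
This is a form of Goncharov's Chow polylogarithm \cite{Gon}. We recall its basic properties, using the regularisation argument of Rojas \cite[\S2.3]{Roj}.

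\begin{lemma}\label{lem:chow}
The integral $\mathcal I$ converges absolutely. It is multilinear, alternating and invariant under $\Cr_n(\CC)$.
\end{lemma}
\begin{proof}
A birational map is an orientation-preserving diffeomorphism between open sets of full measure. This gives invariance, and it lets us pass to a smooth projective model on which the zeros and poles of all the $f_i$ lie on a simple normal crossings divisor $\bigcup E_\alpha$.

Let $a_\alpha$ be the squared norm of a defining section of $E_\alpha$, for some smooth Hermitian metric. Each $\log|f_i|$ is a smooth function plus a linear combination of the $\log a_\alpha$. Replace each $a_\alpha$ by $a_\alpha+\varepsilon$, where $0\leq\varepsilon\leq1$. We have
\[
\dd\log(a_\alpha+\varepsilon)=\frac{a_\alpha}{a_\alpha+\varepsilon}\,\dd\log a_\alpha,
\]
and each $\dd\log a_\alpha$ occurs at most once in a nonzero wedge product. In local coordinates adapted to the divisor, the integrand is therefore bounded by a multiple of
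\[
\Bigl(1+\sum_j\bigl|\log|z_j|\bigr|\Bigr)\prod_j|z_j|^{-1},
\]
uniformly in $\varepsilon$. This function is integrable, which gives convergence and multilinearity. For $\varepsilon>0$ all the functions are smooth, and the integral is alternating by Stokes' theorem. Dominated convergence gives the same for $\varepsilon=0$.
\end{proof}

\begin{theorem}\label{thm:borel}
The Borel class in $\HH^{2n+1}(\PGL_{n+1}(\CC);\R)$ extends to $\Cr_n(\CC)$. The space $\HH_{2n+1}(\Cr_n(\CC))$ is infinite-dimensional.
\end{theorem}
\begin{proof}
Let $\eta=\dd x_1\wedge\dots\wedge\dd x_n$. For $g_0,\dots,g_{2n+1}\in\Cr_n(\CC)$, set
\[
c(g_0,\dots,g_{2n+1})=\mathcal I\left(\frac{g_1\eta}{g_0\eta},\dots,\frac{g_{2n+1}\eta}{g_0\eta}\right).
\]
The nonzero rational $n$-forms are a torsor under the multiplicative group of the function field. On any torsor, an alternating multilinear form evaluated on the differences from the first point is a simplicial cocycle. By Lemma \ref{lem:chow}, $c$ is thus a homogeneous group cocycle.

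The divisor of $\eta$ is $-(n+1)h$, where $h$ is the hyperplane at infinity. For $g_i\in\PGL_{n+1}(\CC)$, we therefore have $g_i\eta/g_0\eta=f_i^{-(n+1)}$ with $\operatorname{div}f_i=g_ih-g_0h$. By the integral formula for the Grassmannian polylogarithm \cite[Proposition 6.2]{GZ}, the restriction of $c$ is a nonzero constant multiple of
\[
\mathcal L^{\mathrm G}_{n+1}(g_0h,\dots,g_{2n+1}h).
\]
Goncharov proved that this cocycle represents a nonzero multiple of the Borel class \cite[Theorem 1.1]{Gon}. This gives the first assertion.

Let $F\subset\CC$ be a totally imaginary number field with $r$ complex places. By Borel and Yang \cite{BY}, the real cohomology of the discrete group $\SL_{n+1}(F)$ equals the continuous cohomology of $\SL_{n+1}(\CC)^r$. So the pullbacks of the Borel class by the $r$ places are linearly independent. Each embedding of $F$ extends to an automorphism of $\CC$, which acts on $\Cr_n(\CC)$. The corresponding $r$ conjugates of $[c]$ are then linearly independent, and $r$ can be arbitrarily large.
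\end{proof}

For $n=2$ the Borel class of degree three extends as well. Indeed, $\HH_3(\PGL_3(\CC))$ is spanned by $\HH_3(\SL_2(\CC))$ and classes from the torus. Both $\kappa_3$ and the Borel class vanish on the latter, and $\kappa_3$ is injective on the former. This argument uses \eqref{eq:line}, which is special to surfaces.

\begin{question}
For which $2\leq m\leq n$ does the Borel class of degree $2m-1$ extend from $\PGL_{n+1}(\CC)$ to $\Cr_n(\CC)$?
\end{question}

\end{document}
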